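# When does the mapping class group of a 3-manifold split over its sphere twists?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brendle, Broaddus and Putman proved that the mapping class group of a connected sum of copies of $S^2\times S^1$ splits over the subgroup generated by sphere twists, and asked about other 3-manifolds. We give a necessary and sufficient condition for splitting, valid for every closed oriented 3-manifold and stated in terms of the prime summands. Splitting can fail, already for $L(8,3)\#(S^2\times S^1)$. We prove that it always holds on a subgroup of finite index. Consequently the mapping class group of every closed oriented 3-manifold is residually finite and has a finite-index subgroup with a finite classifying space.

## 1. Introduction

All 3-manifolds are smooth, connected and oriented, and their diffeomorphisms preserve orientation. Let $M$ be closed, let $\pi=\pi_1(M)$, and let $\operatorname{Mod}(M)=\pi_0\operatorname{Diff}^+(M)$. Let $\operatorname{Twist}(M)$ be the subgroup generated by twists about embedded 2-spheres. By [HW, Proposition 2.1] there is an exact sequence
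$$1\to \operatorname{Twist}(M)\to \operatorname{Mod}(M)\to \operatorname{Out}_M(\pi)\to 1, \tag{$*$}$$
where $\operatorname{Out}_M(\pi)$ is the image of $\operatorname{Mod}(M)$ in $\operatorname{Out}(\pi)$. Write
$$M=P_1\#\cdots\#P_k\#(S^2\times S^1)^{\#g},$$
with each $P_i$ irreducible and not $S^3$. Let $I$ be the set of indices $i$ for which $P_i$ is not a lens space, and put $m=|I|$.

### Previous results

For $k=0$, Laudenbach [La] showed that $(*)$ is an extension of $\operatorname{Out}(F_g)$ by $(\mathbb Z/2)^g$. In that case Brendle, Broaddus and Putman [BBP] proved that $(*)$ splits, that $\operatorname{Twist}(M)\cong H^1(M;\mathbb F_2)$ as a module, and that the stabilizer of a homotopy class of framings is a complement. Robinson Arrieta gave explicit sections, and Udall extended the splitting to doubled handlebodies of infinite type; see [RA].

For general $M$, Chen and Tshishiku [CT] showed that $\operatorname{Twist}(M)\cong(\mathbb Z/2)^{g+\max(m-1,0)}$, building on [He, FW, M1]. Whether $(*)$ splits was asked in [BBP], and the 2026 survey [B+, §10] leaves this open.

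The introduction of [BBP] also asserts that $\operatorname{Mod}(M)$ always splits over the subgroup generated by *nonseparating* sphere twists (see also [B+, §10]). Example 4.1 below shows that this assertion is false. The main theorem of [BBP] is unaffected.

### New results

Let $P$ be closed and irreducible, and let $D\subset P$ be a ball. Let $\operatorname{Mod}(P,D)$ be the mapping class group relative to $D$. The *boundary twist* is the twist about a sphere parallel to $\partial D$. Consider two conditions.

* **(S)** Some spin structure on $P$ is fixed by $\operatorname{Mod}(P)$.
* **(S⁺)** Some homomorphism $\operatorname{Mod}(P,D)\to\mathbb F_2$ is nonzero on the boundary twist.

**Theorem 1 (splitting criterion).** *Suppose $\operatorname{Twist}(M)\neq1$, that is, $g\ge1$ or $m\ge2$. Then $(*)$ splits if and only if both of the following hold:*

* *(a) every $P_i$ satisfies (S);*
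* *(b) if $m\ge2$, then every $P_i$ with $i\in I$ satisfies (S⁺).*

The next result decides (S) for lens spaces, and (S⁺) for all geometric summands and all graph manifolds.

**Theorem 2.**

1. *$L(p,q)$ fails (S) if and only if $p$ is even and $q^2\equiv p+1\pmod{2p}$.*
2. *If $P$ has an orientation-preserving smooth involution with a fixed point, then $P$ fails (S⁺). This applies to every graph manifold, including Seifert and Sol manifolds.*
3. *A hyperbolic $P$ satisfies (S⁺) if and only if every involution in $\operatorname{Isom}^+(P)$ acts freely.*

For example, let $\Sigma$ be the Poincaré sphere. Then $(*)$ splits for $\Sigma\#(S^2\times S^1)^{\#g}$, but not for $\Sigma\#\Sigma$ or $T^3\#T^3$. It splits for every connected sum of hyperbolic manifolds whose isometry groups have odd order.

The other two parts of the theorem of [BBP] also have general forms. Let $G_i\le\pi$ be the free factor $\pi_1(P_i)$, and let $\Omega$ be the set of all conjugates of the $G_i$ with $i\in I$. Consider pairs $(u,\varphi)$ in which $u\in\operatorname{Hom}(\pi,\mathbb F_2)$ vanishes on $G_1,\dots,G_k$, and $\varphi\colon\Omega\to\mathbb F_2$ satisfies
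$$\varphi(\gamma H\gamma^{-1})=\varphi(H)+u(\gamma)\qquad(\gamma\in\pi,\ H\in\Omega).$$
Let $\mathcal V(\pi)$ be the space of these pairs modulo the pairs $(0,\text{constant})$. It is naturally an $\operatorname{Out}(\pi)$-module.

**Theorem 3.**

1. *$\operatorname{Twist}(M)\cong\mathcal V(\pi)$ as $\operatorname{Mod}(M)$-modules.*
2. *There is a homotopy class of framings of $M$ whose stabilizer is a complement to $\operatorname{Twist}(M)$ if and only if $m\le1$ and every $P_i$ satisfies (S).*

For $k=0$, Theorems 1 and 3 recover the result of [BBP]. The last theorem has no hypothesis on the summands.

**Theorem 4 (virtual splitting).** *For every closed oriented $M$, there is a finite-index normal subgroup $\Gamma\le\operatorname{Mod}(M)$ with $\Gamma\cap\operatorname{Twist}(M)=1$. Thus $\operatorname{Twist}(M)\times\Gamma$ has finite index in $\operatorname{Mod}(M)$, and $\Gamma$ embeds in $\operatorname{Out}(\pi)$.*

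**Corollary 5.** *For every closed oriented $M$, the group $\operatorname{Mod}(M)$ is residually finite and has a finite-index subgroup with a finite classifying space. In particular it is virtually torsion-free and has finite virtual cohomological dimension.*

Residual finiteness was known for $\operatorname{Out}(\pi)$ [AMS], but it does not pass to extensions with finite kernel in general. The second property is McCullough's *virtual geometric finiteness*, which he proved for Haken manifolds [M2]; see [HM] for his conjectures on 3-manifold mapping class groups. I know of no earlier proof of either property for general reducible $M$.

### Method

The idea of detecting twists on the frame bundle comes from [BBP]. Separating twists act trivially on homotopy classes of framings, so we work on the universal cover of the frame bundle. There a diffeomorphism of $M$ can be restricted to each prime summand in a way that remembers the boundary twist (§3). A related restriction map, to $B\operatorname{Diff}^+(\bigsqcup P_i)$, was constructed by other methods in [BBS]. Theorem 4 also needs a version for finite quotients of Hendriks' theorem [He] that boundary twists of aspherical manifolds are nontrivial. We prove it using Wu's formula.

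## 2. Preliminaries

### 2.1 The model

Let $X$ be $S^3$ with $k+2g$ open balls removed, and let $P_i^\circ$ be $P_i$ with one open ball removed. Build $M$ by gluing $P_i^\circ$ to a boundary sphere $S_i$ of $X$ and attaching $g$ handles $S^2\times[0,1]$. If $P_i$ and $P_j$ are diffeomorphic as oriented manifolds, we take them to be copies of one manifold and write $P_i=P_j$.

Regard $\pi$ as the deck group of the universal cover $\widetilde M$, and fix a lift $X_0$ of $X$. Let $\widetilde P_i^\circ$ be the component of the preimage of $P_i^\circ$ adjacent to $X_0$, and take $G_i$ to be its stabilizer. Then $\pi=G_1*\cdots*G_k*F_g$. The $G_i$ are self-normalizing and pairwise nonconjugate. They are freely indecomposable and not infinite cyclic, so by Kurosh's theorem every automorphism of $\pi$ permutes their conjugacy classes.

Let $T_i$ be the twist about $S_i$, and let $N_l$ be the twist about the core sphere of the $l$-th handle. Besides $(*)$ and standard consequences of geometrization [AFW], we use the following facts.

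* **(F1)** [CT, §2.2] $\operatorname{Twist}(M)$ is the elementary abelian 2-group with generators $T_1,\dots,T_k,N_1,\dots,N_g$ and relations $T_1\cdots T_k=1$ and $T_i=1$ for $i\notin I$.
* **(F2)** [He; FW; CT, §2.2] If $P\ne S^3$ is irreducible and not a lens space, then the boundary twist is nontrivial in $\operatorname{Mod}(P,D)$.
* **(F3)** [BBP, Lemma 5.1] The twist about a sphere $S$ changes each spin structure by the class in $H^1(M;\mathbb F_2)$ Poincaré dual to $S$.

Put $\mathrm{Sep}=\langle T_1,\dots,T_k\rangle$ and $\mathrm{Han}=\langle N_1,\dots,N_g\rangle$, so that $\operatorname{Twist}(M)=\mathrm{Sep}\times\mathrm{Han}$. For $v\in\mathbb F_2^I$ put $T_v=\prod_{i\in I}T_i^{v_i}$. By (F1), these elements exhaust $\mathrm{Sep}$, and $T_v=1$ exactly when $v$ is constant. By (F3), the stabilizer in $\operatorname{Twist}(M)$ of any spin structure is $\mathrm{Sep}$.

### 2.2 Lifted diffeomorphisms

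Let $Y$ be a closed 3-manifold. Let $\operatorname{Fr}(Y)$ be its oriented frame bundle, $E(Y)$ the universal cover of $\operatorname{Fr}(Y)$, and $\Pi(Y)$ the deck group. Since $Y$ is parallelizable,
$$\Pi(Y)\cong\pi_1(Y)\times\langle z\rangle,$$
where $z$ has order two and is represented by a full rotation in a fibre. The product decomposition is not canonical, but $z$ is. A spin structure is the same as a homomorphism $s\colon\Pi(Y)\to\mathbb F_2$ with $s(z)=1$.

Let $\mathcal D(Y)$ be the group of all lifts to $E(Y)$ of derivatives of diffeomorphisms of $Y$. It is a covering group:
$$1\to\Pi(Y)\to\mathcal D(Y)\to\operatorname{Diff}^+(Y)\to1.$$
Each element of $\mathcal D(Y)$ covers a diffeomorphism of $\widetilde Y$, and $z$ is central. Conjugation on $\Pi(Y)$ induces an action on $\pi_1(Y)$ and the usual action on spin structures.

Let $\mathcal D_0(Y)$ be the identity component and put $A(Y)=\mathcal D(Y)/\mathcal D_0(Y)$. The group $\mathcal D_0(Y)$ centralizes $\Pi(Y)$, so $A(Y)$ acts on $\Pi(Y)$. The kernel of $\mathcal D(Y)\to\operatorname{Mod}(Y)$ is $\Pi(Y)\mathcal D_0(Y)$. We also write $z$ for the image of $z$ in $A(Y)$.

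**Lemma 2.1.** *There is an isomorphism $\operatorname{Mod}(Y,D)\cong A(Y)$ taking the boundary twist to $z$.*

*Proof.* Evaluation at a point of $E(Y)$ over the centre of $D$ is a fibration $\mathcal D(Y)\to E(Y)$. Its fibre is identified with the group of diffeomorphisms fixing a frame, which is homotopy equivalent to the group of those fixing $D$ pointwise. The base is simply connected, so the inclusion of the fibre is an isomorphism on $\pi_0$.

Take the lift of the boundary twist that is the identity over $D$. Across the twisting collar the derivative makes one full rotation, so outside the collar and $D$ this lift equals $z$. Rotating the ball back undoes the twist by an isotopy supported near $D$. The lifted isotopy ends at $z$. ∎

From now on we abbreviate $\mathcal D=\mathcal D(M)$, $\mathcal D_0=\mathcal D_0(M)$ and $\Pi=\Pi(M)$. Let $\Pi_i\le\Pi$ be the preimage of $G_i$. It is its own normalizer in $\Pi$. For $a\in\mathcal D$, let $a(i)$ be the unique index $j$ such that $a\Pi_ia^{-1}$ is conjugate in $\Pi$ to $\Pi_j$. This defines an action of $\mathcal D$ on $\{1,\dots,k\}$.

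## 3. Restriction to a prime summand

Let $U_i=\widetilde M/G_i$. It contains the copy $C_0=\widetilde P_i^\circ/G_i$ of $P_i^\circ$.

**Lemma 3.1.** *The inclusion $C_0\subset P_i$ extends to an open embedding $U_i\subset P_i$ that is an isomorphism on fundamental groups. Moreover, $U_i$ has a compact exhaustion $C_0\subset C_1\subset\cdots$ in which each $C_n$ is the complement in $P_i$ of the interiors of finitely many disjoint balls.*

*Proof.* Call $S^3$ minus the interiors of finitely many disjoint balls a *holed sphere*. The preimage of $\partial X$ cuts $\widetilde M$ into pieces arranged in a tree, and $\pi$ acts on this tree with trivial edge stabilizers. The group $G_i$ fixes one vertex and acts freely on the rest of the tree. So $U_i$ is also a tree of pieces. Its root is $C_0$, and every other piece is the universal cover of $X$, of a handle, or of some $P_j^\circ$.

The universal cover of $P_j$ is $S^3$ or $\mathbb R^3$. Hence each piece other than the root is either a holed sphere, or $\mathbb R^3$ minus the interiors of a locally finite family of disjoint balls. In the second case, shrink the balls inside disjoint neighbourhoods so that they miss the spheres $|x|=1,2,\dots$. These spheres then cut the piece into holed spheres.

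Thus $U_i$ is a locally finite tree of compact pieces, all of which are holed spheres except the root. Let $C_n$ be the union of the pieces at distance at most $n$ from the root. Suppose $C_n$ is embedded in $P_i$ with complement a union of balls. Each piece at distance $n+1$ is attached along one boundary sphere of $C_n$. Since diffeomorphisms of $S^2$ extend over the ball, that piece embeds in the corresponding complementary ball, leaving a union of smaller balls.

Induction gives an injective local diffeomorphism $U_i\to P_i$. It is an isomorphism on fundamental groups because $C_0\to U_i$ and $C_0\to P_i$ are. ∎

Fix these embeddings. Since $E(M)/\Pi_i=\operatorname{Fr}(U_i)$, we may also fix an identification of $E(M)$ with the part of $E(P_i)$ lying over $U_i$. This identifies $\Pi_i$ with $\Pi(P_i)$ and preserves $z$.

**Proposition 3.2.** *If $a\in\mathcal D$ and $a\Pi_ia^{-1}=\Pi_j$, then $P_i=P_j$. One can assign to each such $a$ an element $r_{ji}(a)\in A(P_i)$ so that the following hold.*

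* **(R1)** *$r_{lj}(a')\,r_{ji}(a)=r_{li}(a'a)$ whenever the left side is defined.*
* **(R2)** *$r_{ii}$ is trivial on $\mathcal D_0$, and on $\Pi_i=\Pi(P_i)$ it is the natural map to $A(P_i)$.*
* **(R3)** *Conjugation by $a$, as a map $\Pi_i\to\Pi_j$, is the action of $r_{ji}(a)$ on $\Pi(P_i)$.*
* **(R4)** *The twists $T_j$ and $N_l$ have lifts $t_j,n_l\in\mathcal D$ that act trivially on $\pi$ and satisfy $r_{ii}(t_j)=z^{\delta_{ij}}$ and $r_{ii}(n_l)=1$ for all $i$.*

*Proof.* The element $a$ covers a diffeomorphism of $\widetilde M$ conjugating $G_i$ to $G_j$. It therefore induces a diffeomorphism $h\colon U_i\to U_j$.

The connected submanifold $h(C_n)\subset P_j$ carries the nontrivial group $\pi_1(P_j)$, so it lies in no ball. By irreducibility, each of its boundary spheres bounds a ball on the side away from $h(C_n)$. Hence $h|_{C_n}$ extends over the complementary balls to a diffeomorphism $P_i\to P_j$. In particular $P_i=P_j$.

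The part of $E(M)$ over $C_n$ is connected. So this extension has a lift $b\in\mathcal D(P_i)$ that agrees with $a$ over $C_n$, where we use the $i$-th identification in the source and the $j$-th in the target. We say that $b$ *matches $a$ over $C_n$*.

Suppose $b$ and $b'$ both match $a$ over $C_0$. Then $b^{-1}b'$ is the identity over $P_i^\circ$, so it covers a diffeomorphism supported in a ball. By Cerf's theorem [Ce], that diffeomorphism is isotopic to the identity relative to $P_i^\circ$. Lifting the isotopy gives $b^{-1}b'\in\mathcal D_0(P_i)$. We may therefore define $r_{ji}(a)=[b]$ for any $b$ matching $a$ over $C_0$.

(R1) Let $b$ match $a$ over $C_0$. Let $b'$ match $a'$ over a term of the exhaustion of $U_j$ that contains $h(C_0)$. Then $b'b$ matches $a'a$ over $C_0$.

(R2) A deck transformation matches itself. A path from $1$ to $a$ in $\mathcal D_0$ centralizes $\Pi$, so it induces an isotopy $h_t$ of $U_i$. Extend the isotopy of embeddings $h_t|_{C_0}\colon C_0\to P_i$ to an ambient isotopy of $P_i$, and lift it starting at the identity. Its endpoint lies in $\mathcal D_0(P_i)$ and matches $a$ over $C_0$.

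(R3) Let $b$ match $a$ over $C_0$, and let $x\in\Pi_i$. The deck transformations $axa^{-1}$ and $bxb^{-1}$ agree over $h(C_0)$, so they are equal.

(R4) Support $T_j$ in a thin collar of $S_j$ inside $X$, and support $N_l$ inside its handle. Take the lifts that are the identity over a basepoint of $X_0$ outside the collars. They act trivially on $\pi$, because sphere twists act trivially on the based fundamental group.

Over $\widetilde P_i^\circ$ each of these lifts equals a deck transformation. To find it, follow a path in $X_0$ from the basepoint to $\widetilde P_i^\circ$. The path can avoid the support, except in the case of $t_i$. In that case it crosses the collar once along the rotation axis, where the derivative makes one full rotation. So the deck transformation is $z$ for $t_i$ and is $1$ otherwise. ∎

For $v\in\mathbb F_2^I$ put $t_v=\prod_{i\in I}t_i^{v_i}$, in a fixed order. This element lifts $T_v$, acts trivially on $\pi$, and satisfies
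$$r_{ii}(t_v)=z^{v_i}\qquad(i\in I). \tag{3.1}$$

## 4. Proof of Theorem 1

### Necessity

Suppose $\operatorname{Mod}(M)=\operatorname{Twist}(M)\rtimes\Gamma$. Let $C$ be the centralizer of $\operatorname{Twist}(M)$. Since $\operatorname{Twist}(M)$ is abelian, $C=\operatorname{Twist}(M)\times(\Gamma\cap C)$. Hence
$$\text{each }T\in\operatorname{Twist}(M)\setminus\{1\}\text{ is detected by a homomorphism }C\to\mathbb F_2. \tag{4.1}$$

*Condition (b).* Let $m\ge2$ and $i\in I$. Extension by the identity gives a homomorphism $\operatorname{Mod}(P_i,D)\to\operatorname{Mod}(M)$. Its image lies in $C$, because the generators in (F1) can be supported outside $P_i^\circ$. It sends the boundary twist to $T_i\ne1$. So (4.1) gives (S⁺).

*Condition (a).* Fix $i$ and write $P=P_i$. Choose a boundary sphere $S\ne S_i$ of $X$ whose twist is nontrivial. If $g\ge1$, take an end of a handle. Otherwise $m\geq2$, and we take $S_j$ with $j\in I\setminus\{i\}$.

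Join $S_i$ to $S$ by an arc in $X$. Let $W$ be the union of $P_i^\circ$ with a regular neighbourhood in $X$ of the two spheres and the arc. Then $W$ is $P$ minus the interiors of two balls $D,D'$, with $\partial D=S$. Extension by the identity gives
$$\operatorname{Mod}(P,D\sqcup D')\to\operatorname{Mod}(M).$$
The twists $N_l$ and $T_j$ with $j\ne i$ can be supported outside $W$. They generate $\operatorname{Twist}(M)$, since $T_1\cdots T_k=1$. So the image again lies in $C$. By (4.1) there is a homomorphism $\mu\colon\operatorname{Mod}(P,D\sqcup D')\to\mathbb F_2$ that is nonzero on the twist about $\partial D$.

Pushing $D$ along framed loops in $P\setminus D'$ gives a homomorphism
$$\operatorname{Push}\colon\pi_1\operatorname{Fr}(P)\cong\pi_1\operatorname{Fr}(P\setminus D')\to\operatorname{Mod}(P,D\sqcup D').$$
This is the connecting map of the fibration that restricts diffeomorphisms fixing $D'$ to $D$. It sends $z$ to the twist about $\partial D$. For $f$ fixing $D\sqcup D'$ it satisfies $f\operatorname{Push}(x)f^{-1}=\operatorname{Push}(f_*x)$.

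Thus $\mu\circ\operatorname{Push}$ is a spin structure on $P$ fixed by every such $f$. Every mapping class of $P$ has a representative fixing $D\sqcup D'$, so $P$ satisfies (S).

### Sufficiency

Assume (a) and (b). If $m\ge2$ and $i\in I$, use Lemma 2.1 to choose a homomorphism $\chi_i\colon A(P_i)\to\mathbb F_2$ with $\chi_i(z)=1$. Let $s_i$ be its pullback to $\Pi(P_i)$. This is an invariant spin structure, because $\chi_i$ is invariant under conjugation. In all other cases let $s_i$ be any invariant spin structure on $P_i$. Make the same choices for $i$ and $j$ whenever $P_i=P_j$.

**Step 1: handle twists.** Let $\mathcal S$ be the set of spin structures $s$ on $M$ with $s|_{\Pi_i}=s_i$ for all $i$. By the free product decomposition of $\pi$, this set is nonempty. It is an affine space over the classes in $H^1(M;\mathbb F_2)$ that vanish on all $G_i$. The duals of the handle spheres form a basis of those classes. So by (F3), $\mathrm{Han}$ acts simply transitively on $\mathcal S$.

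The set $\mathcal S$ is invariant under $\operatorname{Mod}(M)$. Indeed, given a mapping class and an index $i$, choose a lift $a$ with $a\Pi_ia^{-1}=\Pi_j$ for some $j$. For $s\in\mathcal S$ and $x\in\Pi_i$, property (R3) and the invariance of $s_i=s_j$ give $s(axa^{-1})=s_i(x)$.

Fix $s\in\mathcal S$, with stabilizer $\operatorname{Mod}(M)_s$. We obtain
$$\operatorname{Mod}(M)=\mathrm{Han}\cdot\operatorname{Mod}(M)_s,\qquad \operatorname{Mod}(M)_s\cap\operatorname{Twist}(M)=\mathrm{Sep}. \tag{4.2}$$
If $m\le1$, then $\mathrm{Sep}=1$ and $\operatorname{Mod}(M)_s$ is a complement.

**Step 2: separating twists.** Let $m\ge2$, and let $\mathcal D_s\le\mathcal D$ be the preimage of $\operatorname{Mod}(M)_s$. Take $a\in\mathcal D_s$ and $i\in I$, and put $j=a(i)$. Write $a=xb$ with $x\in\Pi$ and $b\Pi_ib^{-1}=\Pi_j$. Then $P_j=P_i$, so $j\in I$ and $\chi_j=\chi_i$. Define
$$\lambda_i(a)=s(x)+\chi_i\bigl(r_{ji}(b)\bigr)\in\mathbb F_2.$$
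Any other such factorization has the form $a=(xy^{-1})(yb)$ with $y\in\Pi_j$. By (R1) and (R2), each of the two terms then changes by $s_j(y)$. So $\lambda_i$ is well defined.

Let $a'\in\mathcal D_s$, and let $a'=x'b'$ be a factorization for the index $j$. Then
$$a'a=\bigl(x'\cdot b'xb'^{-1}\bigr)(b'b)$$
is a factorization for the index $i$. Since $b'$ preserves $s$, property (R1) gives
$$\lambda_i(a'a)=\lambda_{a(i)}(a')+\lambda_i(a). \tag{4.3}$$

By (4.3), the elements $a\in\mathcal D_s$ for which $\lambda_i(a)$ is independent of $i\in I$ form a subgroup. This subgroup contains $\Pi$, on which $\lambda_i=s$. It contains $\mathcal D_0$, on which $\lambda_i=0$. It is therefore the full preimage of a subgroup $\Gamma\le\operatorname{Mod}(M)_s$.

By (3.1), $\lambda_i(t_v)=v_i$. So $T_v\in\Gamma$ only if $v$ is constant, and hence $\Gamma\cap\mathrm{Sep}=1$. Given $a\in\mathcal D_s$, put $v_i=\lambda_i(a)$. Then (4.3) gives $\lambda_i(at_v)=0$ for all $i\in I$. Hence $\operatorname{Mod}(M)_s=\Gamma\cdot\mathrm{Sep}$.

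Together with (4.2), this proves $\operatorname{Mod}(M)=\operatorname{Twist}(M)\rtimes\Gamma$. ∎

**Example 4.1.** Let $M=L(8,3)\#(S^2\times S^1)$. Here $\operatorname{Twist}(M)=\langle N_1\rangle\cong\mathbb Z/2$ is central and is generated by a nonseparating twist. The failure to split can be seen in a single relation.

View $M$ as $L(8,3)$ with a handle attached at two balls $D,D'$. Let $f$ be the coordinate swap of $L(8,3)$, isotoped to fix both balls. The group $\Pi(L(8,3))$ is abelian, and formula (5.1) below gives an element $v$ with $f_*v=3v+z$. For $\rho=\operatorname{Push}(v)$ we get
$$N_1=f\rho f^{-1}\rho^{-3}\quad\text{in }\operatorname{Mod}(M).$$
Every homomorphism $\operatorname{Mod}(M)\to\mathbb F_2$ kills the right side. So $\langle N_1\rangle$ has no complement.

## 5. Proof of Theorem 2

**(1)** If $p$ is odd, there is only one spin structure. Let $p$ be even, so that $q$ is odd.

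The lens space is the quotient of $S^3\subset\mathbb C^2$ by the element $v=(1,q)/p$ of the maximal torus $\mathbb R^2/\mathbb Z^2\subset SO(4)$. The orthonormal frame bundle of $S^3$ is $SO(4)$. The preimage of the torus in $\operatorname{Spin}(4)$ is $\mathbb R^2/\Lambda$, where $\Lambda=\{(a,b)\in\mathbb Z^2:a+b\text{ even}\}$. Hence
$$\Pi(L(p,q))=(\mathbb Z^2+\mathbb Zv)/\Lambda,\qquad z=(1,0)=(0,1).$$
There are two spin structures $s$, distinguished by the value $s(v)$.

By Bonahon [Bo] (see also [B+, §4]), $\operatorname{Mod}(L(p,q))$ is generated by complex conjugation and, when $q^2\equiv1\pmod p$, the swap of the two complex coordinates. Conjugation acts on $\Pi(L(p,q))$ by $-1$, so it fixes both spin structures. The swap acts by
$$v\longmapsto\frac{(q,1)}p=qv+\frac{q^2-1}{p}\,z. \tag{5.1}$$
It exchanges the two spin structures exactly when $(q^2-1)/p$ is odd. This is the stated congruence.

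**(2)** At a fixed point, the derivative of the involution is a half-turn. Lift the involution to $\widetilde P$ so that it fixes a point, and then lift it to $a\in\mathcal D(P)$. Both lifts of a half-turn to $\operatorname{Spin}(3)$ have square $-1$. Hence $a^2=z$, and every homomorphism $A(P)\to\mathbb F_2$ kills $z$.

For graph manifolds we use the construction of Montesinos involutions. A graph manifold is a union along tori of pieces $F\times S^1$, with $F$ a disc, an annulus or a pair of pants. Choose a reflection of $F$ that preserves each boundary circle, and multiply it by a reflection of $S^1$. This involution preserves orientation and has fixed points. It equals $-\mathrm{id}$ on each boundary torus in linear coordinates. The gluing maps can be taken linear, so these involutions fit together.

**(3)** Necessity follows from (2). For sufficiency, let $J=\operatorname{Isom}^+(P)$, with preimage $\widetilde J\le\mathcal D(P)$. Mostow rigidity and $(*)$ give $J\cong\operatorname{Mod}(P)$. So $\widetilde J\to A(P)$ is onto, with kernel contained in $\Pi(P)$. The kernel acts trivially on the centreless group $\pi_1(P)$, so it lies in $\langle z\rangle$. By (F2) it is trivial.

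If all involutions act freely, then so does a Sylow 2-subgroup $J_2\le J$. Its preimage in $\widetilde J$ is $\Pi(P/J_2)$. A spin structure on the oriented 3-manifold $P/J_2$ is a homomorphism from this preimage to $\mathbb F_2$ that is nonzero on $z$. Its transfer to $\widetilde J\cong A(P)$ sends the central element $z$ to $[J:J_2]\bmod2$, which is $1$. ∎

Part (3) is closely related to Culler's theorem on lifting Kleinian groups to $SL_2(\mathbb C)$ [Cu].

## 6. Proof of Theorem 3

**(1)** If $m\le1$, then $\mathcal V(\pi)$ is the space of classes $u$ vanishing on all $G_i$. By (F1) and (F3), the action on spin structures gives the required equivariant isomorphism.

Let $m\ge2$, so that $\pi$ is centreless. Let $\mathcal T$ be the kernel of the action of $\mathcal D$ on $\pi$. By $(*)$ and (R4), it is generated by $\mathcal D_0$, $z$, the $t_j$ and the $n_l$. Also $\mathcal T/\langle z\rangle\mathcal D_0=\operatorname{Twist}(M)$, and $r_{ii}(\mathcal T)\subset\langle z\rangle$.

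For $t\in\mathcal T$, $i\in I$, and $x\in\Pi$ lying over $\gamma\in\pi$, define $u$ and $\varphi$ by
$$x^{-1}tx=t\,z^{u(\gamma)},\qquad r_{ii}(x^{-1}tx)=z^{\varphi(\gamma G_i\gamma^{-1})}.$$
Here $u$ is the class by which $t$ changes spin structures, so it vanishes on $G_1,\dots,G_k$. By (F2), $z\neq1$ in $A(P_i)$. Since $r_{ii}(x^{-1}tx)=r_{ii}(t)z^{u(\gamma)}$, the function $\varphi$ is well defined and satisfies the required transformation rule.

The map $t\mapsto(u,\varphi)$ is a homomorphism. It kills $\mathcal D_0$ and sends $z$ to $(0,1)$, so it induces a map $\operatorname{Twist}(M)\to\mathcal V(\pi)$. This map is onto by (F3) and (R4). Both sides have dimension $g+m-1$, so it is an isomorphism.

Equivariance of $u$ is clear. For $\varphi$, take $a\in\mathcal D$ and write $ax=x'b$ with $x'\in\Pi$ and $b\Pi_ib^{-1}=\Pi_j$. Then $a$ carries $x\Pi_ix^{-1}$ to $x'\Pi_jx'^{-1}$. Since $z$ is central, (R1) gives
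$$r_{jj}(x'^{-1}ata^{-1}x')=r_{ji}(b)\,r_{ii}(x^{-1}tx)\,r_{ji}(b)^{-1}=r_{ii}(x^{-1}tx).$$
This is the equivariance of $\varphi$.

**(2)** The homotopy classes of framings inducing a given spin structure form an affine space over $[M,S^3]=\mathbb Z$. They are distinguished by the Hirzebruch defect $p_1(W^4,\sigma)-3\operatorname{sign}(W^4)$, where $\sigma$ is the framing and $\partial W^4=M$. Indeed, the defect is independent of $W^4$ and changes by $\pm4$ under a generator of $\mathbb Z$ [KM]. It is invariant under diffeomorphisms. So a homotopy class of framings has the same stabilizer as its spin structure. Every spin structure is induced by a framing.

If $m\le1$ and all $P_i$ satisfy (S), then Step 1 of §4 gives a spin structure whose stabilizer is a complement.

Conversely, suppose $\operatorname{Mod}(M)_s$ is a complement. It contains $\mathrm{Sep}$, so $m\le1$. The $\operatorname{Mod}(M)$-orbit of $s$ equals its $\operatorname{Twist}(M)$-orbit. By (F3), all members of this orbit have the same restriction to $P_i^\circ$. Applying this to diffeomorphisms supported in $P_i^\circ$ shows that $P_i$ satisfies (S). ∎

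## 7. Proof of Theorem 4

We use the fact that the fundamental group $G$ of a closed 3-manifold is residually finite and good in Serre's sense. Goodness follows from work of Agol, Wise, Wilton–Zalesskii and Cavendish; see [AFW]. In particular,
$$\varinjlim_L H^n(G/L;\mathbb F_2)\xrightarrow{\ \cong\ }H^n(G;\mathbb F_2)\quad\text{for all }n, \tag{7.1}$$
where $L$ runs over the finite-index normal subgroups. The characteristic ones are cofinal.

**Proposition 7.1.** *Let $P\ne S^3$ be closed, irreducible and not a lens space. Then $z$ has nontrivial image in some finite quotient of $A(P)$.*

*Proof.* Put $G=\pi_1(P,p)$, where $p$ is the centre of $D$. If $G$ is finite, then $\operatorname{Mod}(P)$ is finite by $(*)$. So $A(P)$ is finite, and (F2) applies.

Suppose $G$ is infinite, so that $P$ is aspherical. All cohomology below has coefficients in $\mathbb F_2$. By (7.1), there are a finite-index characteristic subgroup $L\le G$ and a class $y\in H^3(G/L)$ that pulls back to the generator of $H^3(P)$. Since $H^5(G)=0$, we may use (7.1) again and shrink $L$ so that
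$$Sq^2y=0.$$

Identify $A(P)$ with $\operatorname{Mod}(P,D)$. Let $A'$ be the subgroup acting trivially on $G/L$ and on the set of spin structures. It has finite index and contains $z$. It suffices to find a homomorphism $A'\to\mathbb F_2$ that is nonzero on $z$, since the normal core of its kernel gives the required quotient.

Suppose there is no such homomorphism. Then $z=a_1^2\cdots a_r^2$ for some $a_1,\dots,a_r\in A'$ and some $r\ge1$.

*A bundle over a surface.* Let $B$ be the connected sum of $r$ projective planes. Over $B$ minus a disc, form a $P$-bundle whose transition maps fix $D$ and whose monodromies along the standard generators are the $a_i$. Its boundary monodromy is the boundary twist. Rotating $D$ gives an isotopy from this twist to the identity that fixes $p$. Use this isotopy to extend the bundle over the disc.

We obtain a smooth bundle $q\colon Z\to B$, with $Z$ a closed 5-manifold and with a section $\sigma$ given by $p$. Let $V$ be the vertical tangent bundle, which is oriented. The bundle $\sigma^*V$ is obtained from trivial bundles over the disc and its complement by clutching with a full rotation. Therefore
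$$\sigma^*w_2(V)=\beta,$$
where $\beta$ generates $H^2(B)$.

*Claim: $w_2(V)=q^*\beta$.* The fibration $\operatorname{Fr}(P)\to\operatorname{Fr}(V)\to B$ gives an exact sequence
$$H^1(\operatorname{Fr}V)\to H^1(\operatorname{Fr}P)^{\pi_1B}\to H^2(B)\to H^2(\operatorname{Fr}V).$$
By the choice of $A'$, a spin structure on $P$ is an element of the second group. It does not come from the first group, because $V$ is not spin. So it maps to $\beta$, and $\beta$ vanishes in $H^2(\operatorname{Fr}V)$. The kernel of $H^2(Z)\to H^2(\operatorname{Fr}V)$ is $\{0,w_2(V)\}$. Also $q^*\beta\neq0$, since $q$ has a section. This proves the claim.

*Wu's formula.* We have $TZ=V\oplus q^*TB$, with $w_1(V)=0$ and $w_2(B)=w_1(B)^2$. So the second Wu class of $Z$ is
$$v_2(Z)=w_2(Z)+w_1(Z)^2=w_2(V)=q^*\beta.$$

The section gives $\pi_1Z=G\rtimes\pi_1B$, and $\pi_1B$ acts trivially on $G/L$. Hence $G\to G/L$ extends to a homomorphism $\pi_1Z\to G/L$. Pulling back $y$ gives a class $\xi\in H^3(Z)$ with $Sq^2\xi=0$ and $\langle\xi,[P]\rangle=1$. But $q^*\beta$ is Poincaré dual to a fibre, so
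$$\langle Sq^2\xi,[Z]\rangle=\langle q^*\beta\smile\xi,[Z]\rangle=\langle\xi,[P]\rangle=1.$$
This is a contradiction. ∎

**Lemma 7.2.** *Suppose $m\ge2$, and let $K_0\le\pi$ have finite index. There is a finite-index characteristic subgroup $L\le\pi$ such that every element of $\pi$ with central image in $\pi/L$ lies in $K_0$.*

*Proof.* The profinite completion $\widehat\pi$ is a free profinite product of two nontrivial groups. In such a product, the centralizer of a nontrivial element of a factor lies in that factor [RZ, Theorem 9.1.12]. So $\widehat\pi$ has trivial centre.

For each finite-index characteristic $L$, let $Z_L\le\widehat\pi$ be the preimage of the centre of $\pi/L$. These closed subgroups form a downward directed family with trivial intersection. By compactness, one of them lies in the open subgroup $\overline{K_0}$. Finally, $\overline{K_0}\cap\pi=K_0$. ∎

*Proof of Theorem 4.* It suffices to find a finite-index subgroup meeting $\operatorname{Twist}(M)$ trivially, and then take its normal core. If $m\le1$, the stabilizer of any spin structure works. Assume $m\ge2$.

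For $i\in I$, let $\mathcal N_i$ be the normalizer of $\Pi_i$ in $\mathcal D$. Compose $r_{ii}$ with the quotient from Proposition 7.1. This gives a homomorphism
$$\theta_i\colon\mathcal N_i\to Q_i,\qquad Q_i\text{ finite},\quad\theta_i(z)\neq1.$$

Since $\Pi\cong\pi\times\langle z\rangle$ and $G_i$ is a free factor, $\Pi$ retracts onto $\Pi_i$. As $\Pi$ is finitely generated, it has a finite-index characteristic subgroup $K$ lying in the kernel of each composite $\Pi\to\Pi_i\to Q_i$. Then $K$ is normal in $\mathcal D$, and
$$K\cap\mathcal N_i=K\cap\Pi_i\subset\ker\theta_i.$$
So $\theta_i$ extends to a homomorphism $\theta_i\colon K\mathcal N_i\to Q_i$ that is trivial on $K$. The subgroup $K\mathcal N_i$ has finite index in $\mathcal D$, because $\Pi\mathcal N_i$ is the stabilizer of the index $i$.

Apply Lemma 7.2 to the image $K_0$ of $K$ in $\pi$, obtaining $L$. Let $\mathcal G\le\mathcal D$ consist of the elements that

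* lie in the kernel of $\theta_i\colon K\mathcal N_i\to Q_i$ for every $i\in I$,
* act trivially on $\pi/L$, and
* fix every spin structure on $M$.

Then $\mathcal G$ has finite index in $\mathcal D$ and contains $\mathcal D_0$. Let $\Gamma$ be its image in $\operatorname{Mod}(M)$.

An element of $\Gamma\cap\operatorname{Twist}(M)$ fixes all spin structures, so it equals some $T_v$. The kernel of $\mathcal D\to\operatorname{Mod}(M)$ is $\Pi\mathcal D_0$, so $t_vx\in\mathcal G$ for some $x\in\Pi$. Since $t_v$ acts trivially on $\pi$, the image of $x$ in $\pi/L$ is central. By the choice of $L$, we can write $x=\kappa z^\varepsilon$ with $\kappa\in K$ and $\varepsilon\in\mathbb F_2$. Now (3.1) gives
$$1=\theta_i(t_vx)=\theta_i(z)^{v_i+\varepsilon}\qquad\text{for all }i\in I.$$
Thus $v$ is constant, and $T_v=1$. ∎

## 8. Proof of Corollary 5

The group $\operatorname{Out}(\pi)$ is residually finite for every compact 3-manifold [AMS]. By Theorem 4, a finite-index subgroup of $\operatorname{Mod}(M)$ embeds in it. So $\operatorname{Mod}(M)$ is residually finite.

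Say that a group has *type F* if it has a finite classifying space, and *type VF* if a finite-index subgroup has type F. Type F passes to finite-index subgroups and is closed under extensions. The subgroup $\operatorname{Out}_M(\pi)$ has finite index in $\operatorname{Out}(\pi)$; see [BT, Theorem 1.3 and Proposition 4.1]. So by Theorem 4 it suffices to show that $\operatorname{Out}(\pi)$ has type VF. We deduce this from known results.

If $P$ is closed and aspherical, then $\operatorname{Out}(\pi_1P)$ has type VF. For Haken $P$ this is [M2], together with Waldhausen's theorem. Otherwise $P$ is hyperbolic or a non-Haken Seifert manifold, and the group is finite [M2, HM]. This settles the case of prime $M$, since $\operatorname{Out}(\pi)$ is finite for the remaining prime manifolds.

For free products, Guirardel and Levitt [GL, Corollary 5.3 and Theorem 5.2(ii)] prove the following.

1. Suppose each $G_i$ is finitely generated and has a finite-index normal subgroup $H_i$ such that $H_i$ and $H_i/Z(H_i)$ are torsion-free and $\operatorname{Out}(H_i)$ is virtually torsion-free. Then $\operatorname{Out}(\pi)$ is virtually torsion-free.
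2. If $\operatorname{Out}(\pi)$ is virtually torsion-free, and all $G_i$ and $\operatorname{Aut}(G_i)$ have type VF, then $\operatorname{Out}(\pi)$ has type VF.

For the first statement, take $H_i=1$ if $G_i$ is finite. If $P_i$ is aspherical and not Seifert fibred, then $G_i$ is centreless, and we take $H_i=G_i$. If $P_i$ is aspherical and Seifert fibred, take the group of a finite regular cover that is a circle bundle over an orientable surface. Then $H_i/Z(H_i)$ is a torsion-free surface group or is trivial.

For the second statement, only $\operatorname{Aut}(G_i)$ with $G_i$ infinite needs an argument. The group $\operatorname{Inn}(G_i)$ is $G_i$, or is trivial, or is the fundamental group of a closed Euclidean or hyperbolic 2-orbifold. In each case it has finitely many conjugacy classes of torsion elements, and its torsion-free finite-index subgroups have type F.

The group $\operatorname{Aut}(G_i)$ is residually finite, because $G_i$ is finitely generated and residually finite. So it has a finite-index subgroup whose intersection with $\operatorname{Inn}(G_i)$ is torsion-free. Shrink this subgroup so that its image in $\operatorname{Out}(G_i)$ has type F. It is then an extension of groups of type F. Thus $\operatorname{Aut}(G_i)$ has type VF, and hence so does $\operatorname{Out}(\pi)$. ∎

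## References

* **[AFW]** M. Aschenbrenner, S. Friedl, H. Wilton, *3-Manifold Groups*, European Mathematical Society, 2015.
* **[AMS]** Y. Antolín, A. Minasyan, A. Sisto, Commensurating endomorphisms of acylindrically hyperbolic groups and applications, *Groups Geom. Dyn.* 10 (2016).
* **[B+]** P. Bader, R. Boyd, G. Carfora, G. Corrigan, D. Galvin, C. Nagy, J. Nicholson, W. Niu, I. Nonino, M. Pencovitch, M. Powell, A survey on mapping class groups of 3-manifolds, arXiv:2609.00233.
* **[BBP]** T. Brendle, N. Broaddus, A. Putman, The mapping class group of connect sums of $S^2\times S^1$, *Trans. Amer. Math. Soc.* 376 (2023), 2557–2572. Citations refer to arXiv:2012.01529.
* **[BBS]** R. Boyd, C. Bregman, J. Steinebrunner, The prime decomposition fibre sequence for moduli spaces of reducible 3-manifolds, arXiv:2604.02099.
* **[Bo]** F. Bonahon, Difféotopies des espaces lenticulaires, *Topology* 22 (1983).
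* **[BT]** C. Bregman, B. Tshishiku, Sphere decomposition for finite subgroups of 3-manifold mapping class groups, arXiv:2610.31798.
* **[Ce]** J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois* $(\Gamma_4=0)$, Lecture Notes in Math. 53, 1968.
* **[CT]** L. Chen, B. Tshishiku, Nielsen realization for sphere twists on 3-manifolds, arXiv:2204.04820.
* **[Cu]** M. Culler, Lifting representations to covering groups, *Adv. Math.* 59 (1986).
* **[FW]** J. Friedman, D. Witt, Homotopy is not isotopy for homeomorphisms of 3-manifolds, *Topology* 25 (1986).
* **[GL]** V. Guirardel, G. Levitt, The outer space of a free product, *Proc. London Math. Soc.* 94 (2007); arXiv:math/0501288.
* **[He]** H. Hendriks, Applications de la théorie d'obstruction en dimension 3, *Mém. Soc. Math. France* 53 (1977).
* **[HM]** S. Hong, D. McCullough, Mapping class groups of 3-manifolds, then and now, *Contemp. Math.* 597 (2013).
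* **[HW]** A. Hatcher, N. Wahl, Stabilization for mapping class groups of 3-manifolds, *Duke Math. J.* 155 (2010).
* **[KM]** R. Kirby, P. Melvin, Canonical framings for 3-manifolds, *Turkish J. Math.* 23 (1999).
* **[La]** F. Laudenbach, Sur les 2-sphères d'une variété de dimension 3, *Ann. of Math.* 97 (1973).
* **[M1]** D. McCullough, Topological and algebraic automorphisms of 3-manifolds, in Lecture Notes in Math. 1425, 1990.
* **[M2]** D. McCullough, Virtually geometrically finite mapping class groups of 3-manifolds, *J. Differential Geom.* 33 (1991).
* **[RA]** J. A. Robinson Arrieta, An explicit section of the Laudenbach exact sequence of the mapping class group of connect sums of $S^2\times S^1$, arXiv:2310.13527; An explicit section of the Laudenbach-type exact sequence of the big mapping class group of $M_\Gamma$, arXiv:2610.24912.
* **[RZ]** L. Ribes, P. Zalesskii, *Profinite Groups*, 2nd ed., Springer, 2010.
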